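\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\epsilon}\newcommand{\om}{\omega}
\newcommand{\hh}{\hat h}\newcommand{\g}{\mathfrak g}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}
\newcommand{\m}{\mathsf m}\newcommand{\Nm}{\mathsf N}
\newcommand{\U}{\mathcal U}\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}\newcommand{\Rc}{\mathcal R}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\im}{Im}

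\begin{document}
\title[Lehmer Bounds for Abelian Varieties]{Lehmer-Type Height Lower Bounds for Abelian Varieties of Every Dimension over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over the function field $K$ of a curve in characteristic $0$. We prove unconditionally that every point of positive canonical height satisfies $\hh(P)\ge C[K(P):K]^{-2}$. If $A$ is geometrically simple of dimension $g\ge2$, the exponent $2$ may be replaced by $3/2+\e$, and by $1+1/g+\e$ if $\End(A_{\bar K})=\ZZ$. A place of totally multiplicative reduction lowers these exponents by $1/13$. In particular, Lehmer's inequality $\hh(P)\ge C/[K(P):K]$ holds if $A$ has such a place, $\End(A_{\bar K})=\ZZ$, and $g\ge14$.
\end{abstract}
\maketitle

\section{Introduction}

Lehmer asked whether the height of an algebraic number, when it is not zero, is bounded below by a constant divided by the degree. For the canonical height on an abelian variety $A/K$, the corresponding estimate is \emph{Lehmer's inequality}
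\begin{equation}\label{lehmer}
\hh(P)\ge C\,[K(P):K]^{-1}.
\end{equation}
If $A$ is simple of dimension $g$, and not isotrivial in the function field case, one expects that the exponent $1$ can be replaced by $1/g$; see \cite{DH}.

Looper and Silverman \cite{LS} considered abelian surfaces over function fields of characteristic $0$ that have bad reduction, and whose stable bad fibers are all totally multiplicative. They bounded an average of the Bernoulli part of the height, and deduced a Lehmer-type bound with exponent $2$ from an unproven hypothesis on the intersection part. In this paper we prove: (1) that bound, with no hypothesis and in every dimension; (2) smaller exponents for all simple abelian varieties of dimension at least $2$; (3) the inequality \eqref{lehmer} for a large class of totally degenerate abelian varieties.

The exponents involve the endomorphisms of $A$. For $A$ geometrically simple, let $q$ be the largest number of pairwise orthogonal non-zero idempotents in $\End(A_{\bar K})\otimes\RR$. It divides $g$. We set
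\[
e=q\quad\text{if $q<g$},\qquad e=1\quad\text{if $q=g$}.
\]
Thus $e=1$ if $\End(A_{\bar K})=\ZZ$ or if $g$ is prime, and $e\le g/2$ whenever $g\ge2$.

\begin{theorem}\label{main}
We use the following notation.
\begin{itemize}
\item[$k$] an algebraically closed field of characteristic $0$.
\item[$K$] the function field of a curve over $k$.
\item[$A$] a geometrically simple abelian variety of dimension $g$ over $K$.
\item[$\hh$] the canonical height attached to an ample symmetric divisor.
\end{itemize}
Define $\kappa_0$ in either of the following ways.
\begin{itemize}
\item[(a)] $\kappa_0=1+e/g$.
\item[(b)] $\kappa_0=12/13+e/g$, provided that $g\ge2$ and that $A$ has a place of potentially totally multiplicative reduction.
\end{itemize}
Then for every $\kappa>\kappa_0$ there is a $C>0$ such that
\[
\hh(P)\ge C\,[K(P):K]^{-\kappa}\quad\text{for all $P\in A(\bar K)$ with $\hh(P)>0$.}
\]
\end{theorem}

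\begin{corollary}\label{cor}
Let $A/K$ be any abelian variety, and let $P$ range over the points of $A(\bar K)$ of positive height.
\begin{itemize}
\item[(a)] We have $\hh(P)\gg[K(P):K]^{-2}$. If $A_{\bar K}$ has no elliptic isogeny factor, then $\hh(P)\gg_\e[K(P):K]^{-3/2-\e}$.
\item[(b)] If $A$ is a geometrically simple surface with a totally multiplicative place, then $\hh(P)\gg_\e[K(P):K]^{-37/26-\e}$.
\item[(c)] If $A$ is geometrically simple, has a totally multiplicative place, and satisfies $g>13e$, then \eqref{lehmer} holds.
\end{itemize}
\end{corollary}

\begin{remark}
We do not reach the conjectural exponent $1/g$, and for surfaces we do not reach \eqref{lehmer}. The proof does not give explicit constants. On the other hand, nothing is assumed about the monodromy group, which may have infinite index in the integer points of its Zariski closure.
\end{remark}

\begin{remark}
Here is the idea of the proof when $e=1$. If $P$ has degree $D$ and height $\delta^2$, then its conjugates form a set of $D$ points in a real torus of dimension $2g$, and monodromy preserves this set up to errors of size $\delta$. We show that the set is typically separated at scale $\rho\approx D^{-1/2g}$. A unipotent monodromy $u$ satisfies $(u-1)^2=0$, so it yields about $D$ approximate three-term progressions in the set. Unless these are almost exact, analytic continuation turns them into $D(\rho/\delta)^2$ progressions with error $\rho$, whereas separation allows only $D^2$. This gives $\delta^2\gtrsim D^{-1-1/g}$. If they are almost exact, then the conjugates lie near torsion points of small order, which we rule out by potential theory.
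\end{remark}

\section{Earlier Results and Methods}

Write $D=[K(P):K]$. Over number fields, Masser's transcendence method \cite{Ma} gives lower bounds whose exponents grow linearly with $g$. Hindry and Silverman \cite{HS} used Fourier averaging to obtain $D^{-2}(\log D)^{-2}$ for elliptic curves with non-integral $j$-invariant.

Over function fields, Silverman \cite{Si} proved $\hh(P)\gg D^{-2}$ for non-torsion points on non-isotrivial elliptic curves. After \cite{LS}, Looper \cite{Lo} proved unconditionally that
\[
\hh(P)\gg D^{-2g-3}(\log D)^{-2g}
\]
for simple abelian varieties with a place of stable bad reduction, over a wide class of fields. The theorems of Looper--Yap \cite{LY} and Gao--Gu \cite{GG} on the Lang--Silverman conjecture concern the complementary problem, in which the field is fixed and $A$ varies.

We do not use local heights. Our starting point, the action of monodromy on Betti coordinates, comes from the proof of the geometric Bogomolov conjecture by Cantat, Gao, Habegger and Xie \cite{CGHX}. Section~\ref{sec:sep} is in the spirit of the rigidity theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and of the local entropy averages of Hochman and Shmerkin \cite{HoS}. Negative powers of a norm are used as by Eskin and Margulis \cite{EM}, and the variation of the Hodge norm as by Forni \cite{Fo}. Section~\ref{sec:orb} follows the method of Bourgain--Gamburd and Bourgain--Varj\'u \cite{BV}. For absolutely simple monodromy, the much stronger theorem of He and de Saxc\'e \cite{HdS} could be used in place of Lemma~\ref{flat}.

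\section{An Overview of Monodromy and Betti Coordinates}\label{sec:over}

Theorem~\ref{main} is unaffected by finite extensions of $K$, isogenies, and changes of divisor. The data descend to a countable algebraically closed subfield of $k$. We embed that field in $\CC$ and extend the embedding to accommodate any given $P$. So we may assume that $K=\CC(B)$ for a projective curve $B$, that $A$ is principally polarized and semistable, that its endomorphisms are defined over $K$, and that its monodromy group has connected Zariski closure.

If $A$ has good reduction everywhere, then $[K(P):K]\hh(P)$ is the degree of the pull-back of a rigidified symmetric line bundle on the abelian scheme. It is an integer, and \eqref{lehmer} follows. We therefore assume that there are places of bad reduction, which we call \emph{cusps}. We fix one of them, totally multiplicative in case (b). The complement $B^\circ$ of the cusps carries its hyperbolic metric, with Laplacian $\Delta$ and universal cover $\tilde B$.

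\subsection{Monodromy}
Write $A_b=V_b/\Lambda_b$. Over $\tilde B$ the flat connection $\nabla$ identifies all fibers with one real torus $\TT=V/\Lambda$. Let $\Gamma$ be the monodromy group, $G$ its Zariski closure, and $\g$ the Lie algebra of $G$. Let $u=1+N$ be the monodromy at the chosen cusp, so $N\ne0$ and $N^2=0$. The group $G$ is semisimple \cite[4.2.9]{De} and is normalized by the Hodge circle of every fiber \cite{An}.

\begin{lemma}\label{mono}
\textup{(a)} The group $G$ is $\QQ$-simple, and its commutant is $\End(A)\otimes\QQ$. Hence $\Lambda\otimes\QQ$ is irreducible and the $\Gamma$-conjugates of $N$ span $\g$. Moreover $N$ is non-zero on every non-zero invariant subspace of $V\otimes\CC$.

\textup{(b)} Some element of $\g_\RR$ is invertible on $V$. If the cusp is totally multiplicative, then $\gamma\ker N\cap\ker N=0$ for generic $\gamma\in G$.
\end{lemma}

\begin{proof}
(a) Let $G'$ be a $\QQ$-simple factor in which $N$ has a non-zero component. Its invariants define a proper abelian subvariety, so they vanish. As $G'$ is generated by rational unipotents, it acts unitarily on no non-zero subspace of $V\otimes\CC$. In particular it preserves no non-zero subspace of pure Hodge type. The commutant of $G'$ is a Hodge substructure of $\End V$. An element of it of type $(\pm1,\mp1)$ has pure image, so the commutant has type $(0,0)$. Then $\Gamma$ preserves a definite form on it and acts through a finite group, which is trivial because $G$ is connected. So this commutant is $\End(A)\otimes\QQ$. It contains the other factors of $G$ and commutes with them, whence $G=G'$.

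(b) The complex structure of a fiber normalizes $\g_\RR$, so it equals $J_1+J_2$ with $J_1\in\g_\RR$ and $J_2$ central in the commutant. On each complex irreducible constituent, $J_1$ has exactly two eigenvalues and trace $0$, so it is invertible. If $\ker N$ is Lagrangian, then $\exp(\frac\pi2J_1)\ker N=(J_1+J_2)\ker N$ is transverse to it.
\end{proof}

Rosati-symmetric primitive idempotents $p_1,\dots,p_q$ give a flat orthogonal decomposition $V=\bigoplus V_i$ into irreducible subspaces of dimension $2g/q$. Put
\[
c=\min\{\dim\g_\CC v:0\ne v\in V\otimes\CC\}\ge2.
\]

\begin{lemma}\label{numer}
We have $c=2$ if and only if $q=g$. In that case $\End(A)\otimes\QQ$ is a totally real field $F$ of degree $g$ and $G=\operatorname{Res}_{F/\QQ}\mathrm{SL}_2$. Let $\Oc=\Oc_F$ in that case and $\Oc=\ZZ$ otherwise, and let $f$ be the rank of $\Oc$. Then
\begin{equation}\label{num}
\frac4{cf}\le\kappa_0\quad\text{and}\quad\frac{2(1+1/f)}{c+1}\le\kappa_0.
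\end{equation}
\end{lemma}

\begin{proof}
The complex constituents have a common dimension $s$, and $2g/q\in\{s,2s\}$. The minimum $c$ is attained at a highest weight vector, and the stabilizer of its line has codimension $c-1$. A complement is spanned by conjugates of $N$, which have square zero. So $c\le s\le2^{c-1}$ by Poincar\'e--Birkhoff--Witt.

Suppose that $s=2$. The division algebra $\End(A)\otimes\QQ$ acts on the image of $N$, so it has dimension at most $g$, while its maximal subfields have degree $2g/s=g$. Hence it is a field, and the constituents are pairwise non-isomorphic. They are self-dual, so the field is totally real, and Goursat's lemma identifies $G$. This proves the first assertions, and \eqref{num} is then immediate.

Otherwise $f=1$ and $e/g\ge1/s$. An irreducible representation of dimension $4$, on which an element that is non-zero in every simple factor has square zero, is standard for $\mathfrak{sl}_4$ or $\mathfrak{sp}_4$ and has $c=4$. So if $c=3$, then $s=3$. In that case $N$ cannot have rank $g$, and $\kappa_0=4/3$. If $c=4$, then $\kappa_0\ge12/13+1/8>1$. If $c\ge5$, then \eqref{num} is clear.
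\end{proof}

\subsection{The Hodge norm}
Let $\|\cdot\|$ be the Hodge norm on $V_b$, and also the distance to $0$ in $A_b$. The Chern connection of the Lie algebra bundle is $\nabla+S$. In an orthonormal frame of $B^\circ$, the components $S_1$ and $S_2=iS_1$ are symmetric and $\CC$-antilinear, and they are bounded by the Schwarz lemma. For a local holomorphic section $z$, the curvature formula gives
\begin{equation}\label{hodge}
d\|z\|^2=2\langle\nabla z+Sz,z\rangle,\qquad
\Delta\|z\|^2=2\|\nabla z+Sz\|^2+2\|Sz\|^2.
\end{equation}

\begin{lemma}\label{norm}
Let $0<\beta<2$. There are a Finsler norm $|z|\asymp\|z\|$ and a positive continuous function $k_0$ on $B^\circ$ such that, for every non-vanishing holomorphic $z$, the function $\lambda=\log|z|$ satisfies $|d\lambda|\ll1+\|\nabla z\|/\|z\|$ and
\[
\Delta\lambda\ge k_0+\max\bigl\{0,\ \beta|d\lambda|^2-C\|\nabla z\|^2/\|z\|^2\bigr\}.
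\]
\end{lemma}

\begin{proof}
By \eqref{hodge}, the function $\lambda_0=\log\|z\|$ satisfies
\begin{equation}\label{l0}
\Delta\lambda_0\ge\|Sz\|^2/\|z\|^2,\qquad\sqrt2\,|d\lambda_0|\le(\|Sz\|+\|\nabla z\|)/\|z\|.
\end{equation}
The degree of a subbundle of the Lie algebra of the N\'eron model is its curvature integral \cite[\S5]{Ko}. This is negative unless the subbundle is flat and unitary, which Lemma~\ref{mono} excludes. So the dual bundle $\mathcal E$ is ample \cite{Ha}.

Let $\Sigma$ be the divisor of cusps, give $\Oc_B(\Sigma)$ a positively curved metric, and choose sections $s_j$ generating $\operatorname{Sym}^n\mathcal E(-2\Sigma)$ for some $n$. Then $\lambda_1=\frac1{2n}\log(\sum|s_j(z)|^2/\|1_\Sigma\|^2)$ has Laplacian bounded below by a positive function of $b$, and $\lambda_1-\lambda_0\to-\infty$ at the cusps. Take a regularized maximum of $\lambda_1$ and $\lambda_0-C$, with $C$ so large that it equals $\lambda_1$ over some disc. Add a small smooth function on $B$ that is strictly subharmonic outside a smaller disc. We obtain a function $\lambda_0+\varphi$ with $\varphi$ bounded,
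\[
\Delta(\lambda_0+\varphi)\gg k_1,\qquad|d\varphi|^2\ll k_1+\|\nabla z\|^2/\|z\|^2,
\]
where $k_1$ is the density of a smooth area form on $B$. By \eqref{l0}, we may take $\lambda=\lambda_0+\eta\varphi$ for small $\eta>0$.
\end{proof}

Near a cusp of toric rank $r$ we use a coordinate $t=\exp(2\pi i\zeta)$ in which the metric is $|d\zeta|/T$, where $T=\im\zeta$. We extend $T$ to a smooth function $T\ge1$ on $B^\circ$. The lattice is $\ZZ^g+\tau\ZZ^g$, where
\[
\tau=\zeta\operatorname{diag}(Q_0,0)+\tau_0(t),
\]
with $Q_0$ positive definite of size $r$ and $\tau_0$ holomorphic at $0$. Write $z=(z',z'')\in\CC^r\times\CC^{g-r}$ and $z=y_0+\tau y$ with $y_0,y$ real. Then
\begin{equation}\label{cusp}
\|z\|^2\asymp|z'|^2/T+|z''|^2,\qquad T|dy'|^2+|dy''|^2\ll\|\nabla z\|^2,
\end{equation}
and non-zero lattice vectors have norm $\gg T^{-1/2}$. At the chosen cusp we put $\U=\{|\operatorname{Re}\zeta|<\frac12,\ 2<T<3\}$.

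\subsection{Sheets}
A point $P$ defines a connected branched cover $X\to B^\circ$, with fibers $\Omega_b$, and a holomorphic map $\om\mapsto x(\om)\in A_b$. We call the points $\om\in X$ \emph{sheets}. Let $\mu_b$ be the image under $x$ of the uniform probability on $\Omega_b$. Let $\m_j$ be the normalized hyperbolic area on the $j$-fold fiber power of $X$, and put $\m=\m_1$. Then
\begin{equation}\label{betti}
\int_X\|\nabla x\|^2\,d\m\ll\hh(P).
\end{equation}
Indeed, the integrand is a multiple of the Betti form. If $\alpha$ is a Fubini--Study form on a projective model, then $j^{-2}[j]^*\alpha$ tends to the Betti form with locally uniformly convergent potentials, and \eqref{betti} follows from Tate's limit and positivity; cf.\ \cite{CGHX}.

\emph{From now on we suppose that Theorem~\ref{main} fails for some $\kappa>\kappa_0$.} Then there is a sequence of non-torsion points $P$ and of real numbers $D\to\infty$ with
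\[
[K(P):K]\le D,\qquad\hh(P)=\delta^2,\qquad\delta=D^{-\kappa/2}.
\]
We put $L=\log D$ and pass to subsequences freely. ``With high probability'' (w.h.p.) means with probability $1-o(1)$. We fix $a>e/2g$ such that
\begin{equation}\label{choice}
\kappa-2a>1\ \text{ in case (a)},\qquad\kappa-2a>12/13\ \text{ in case (b)},
\end{equation}
and put $\rho=D^{-a}$. The number $\e>0$ is small and fixed. In expressions $D^{C\e}$, the constant $C$ may change from line to line but does not depend on $\e$.

Let $W$ be the quadratic Wasserstein distance on $\TT$. Transporting sheets along segments and using \eqref{betti}, we get $\iint W(\mu_b,\mu_{b'})^2\,db\,db'\ll\delta^2$ over any relatively compact disc in $\tilde B$. Also $\mu_{\gamma b}=\gamma\mu_b$. We call a bounded sequence of points $b\in\tilde B$ \emph{good} if
\[
\int_\U W(\mu_b,\mu_{b'})^2\,db'\ll\delta^2\quad\text{and}\quad W(\gamma\mu_b,\mu_b)\ll_\gamma\delta\ \text{ for all $\gamma\in\Gamma$}.
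\]
By Markov's inequality, a random point of $B^\circ$ has a good lift with probability as close to $1$ as we like. At a good point there is, for each $\gamma$, a permutation $\pi_\gamma$ of $\Omega_b$ with $x\circ\pi_\gamma=\gamma x+O(\delta)$ in mean square. On composing, the error is $O(C^j\delta)$ for a word of length $j$, and $O(j^2\delta)$ for the $j$th power of a conjugate of $u$.

\section{A Bound for the Sheets Near the Zero Section}

\begin{proposition}\label{rep}
Let $x$ be a non-zero section of $A$ over a connected cover $X$, and suppose that $\int\|\nabla x\|^2d\m\le\eta^2$. Then the sheets over $\U$ with $\|x\|\le\sqrt\eta$ have measure $O_\e(\eta^{1-\e})$, uniformly in $X$.
\end{proposition}

\begin{proof}
We may assume that $\eta$ is small. Let $\iota=c_1T^{-1/2}$ be less than the injectivity radius of the fibers, and let $T_0=c_2/\eta$ be such that $\iota\ge2\sqrt\eta$ for $T\le2T_0$. Define $\chi$ by $\chi'(\lambda)=(1+\exp(2\lambda)/\eta)^{-\beta/2}$ and $\chi(\infty)=0$. Put
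\[
\psi=\chi_0(\|z\|/\iota)\,\chi(\log|z|),
\]
where $z$ is the shortest lift of $x$ and $\chi_0$ is a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We have $\chi''=-\beta\chi'|z|^2/(|z|^2+\eta)$, and $\chi,\chi'\ll(\eta T)^{\beta/2}$ where the cutoff varies. So Lemma~\ref{norm} and \eqref{hodge} give, for $T\le2T_0$,
\[
\Delta\psi\ge c_3k_0\mathbf 1_{\|x\|\le\sqrt\eta}-C\|\nabla x\|^2/\eta-C(\eta T)^{\beta/2}.
\]
This holds as an inequality of measures, since the zeros of $x$ are isolated and contribute positively. We integrate against $\min\{1,(2-T/T_0)^+\}$. If $\theta$ is the measure to be bounded and $\bar\psi(T)$ is the mean of $\psi$ over a horocycle, we obtain
\begin{equation}\label{stokes}
c_4\theta\le C\eta^{\beta/2}+\sum_{\text{cusps}}\frac{\bar\psi(2T_0)-\bar\psi(T_0)}{T_0}.
\end{equation}
It remains to bound each numerator above by $O(\log T_0)$.

Fix a cusp. For small $c_5$ and $T\ge T_0$, the region $|\im z_j|<c_5T$ ($j\le r$), $|z_j|<c_5$ ($j>r$), taken modulo $\ZZ^r$, embeds in the fiber, and $y$ is bounded on it. We define one function $\psi_j\le0$ for each coordinate.

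For $j>r$, let $\psi_j$ be $\log|z_j|$ times a cutoff supported in $|z_j|<c_5/2$. Then $\Delta\psi_j\ge-C|dz_j|^2\ge-C(\|\nabla x\|^2+|dt|^2)$.

For $j\le r$, let $h(w)$ be $4+\log|\sin\pi w|$ if $|\im w|\le1$, and the maximum of this and $4|\im w|$ otherwise. It is subharmonic and equals $4|\im w|$ for $|\im w|\ge5$. Choose a smooth $\phi(s)\ge\max\{|s|,5\}$ that equals $|s|$ for $|s|\ge10$, and put
\[
\psi_j=h(z_j)-4(T/T_0)\,\phi(T_0\im z_j/T).
\]
This vanishes for $|\im z_j|\ge10T/T_0$. As $T$ and $\im z_j$ are harmonic, \eqref{cusp} gives
\[
\Delta\psi_j\ge-CTT_0\,|d(\im z_j/T)|^2\ge-CT_0(\|\nabla x\|^2+1/T).
\]

The last bound therefore holds for $\Psi=\max_j\psi_j$, extended by zero outside the region. Its right side has integral $O(\eta)$ over $T\ge T_0$. So the negative part of $\bar\Psi''$ has mass $O(\eta)$. Since $\bar\Psi\le0$ on $[T_0,\infty)$, this forces $\bar\Psi'\le C\eta$, and so $\bar\Psi(2T_0)-\bar\Psi(T_0)\le C$. For $T_0\le T\le2T_0$, both $\psi$ and $\Psi$ equal $\min\{0,\log\|x\|\}+O(\log T_0)$. The proposition follows from \eqref{stokes} with $\beta=2-2\e$.
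\end{proof}

\begin{corollary}\label{repcor}
Let $b$ be good, and let $0\ne\alpha\in\End(A)$ satisfy $\|\alpha\|\delta\le\eta$. Then $\mu_b\{x:\|\alpha x\|\le\sqrt\eta\}\ll\eta^{1-\e}$.
\end{corollary}

\begin{proof}
Passing from $b$ to a random $b'\in\U$ moves $\alpha x$ by more than $\sqrt\eta$ with probability $O(\eta)$. Apply Proposition~\ref{rep} to $\alpha P\ne0$, with $C\eta$ in place of $\eta$.
\end{proof}

\section{A Separation Property of the Sheets}\label{sec:sep}

\begin{proposition}\label{sep}
Let $e/2g<a_1<a_2<\kappa/2$. For an $\m$-random sheet, w.h.p.
\[
\mu_b\bigl(B(x,D^{-a_1})\bigr)\le D^{o(1)}\mu_b\bigl(B(x,D^{-a_2})\bigr).
\]
\end{proposition}

It suffices to treat the measure $\mu$ on $\TT$ attached to a good base point. Given a Euclidean norm on $V$, let $x$ have law $\mu$, let $Z$ be an independent standard Gaussian vector, and let $\exp\ell$ be the density of $Y=x+Z\in\TT$. Write $\ell'$ for the gradient and $\Pi=-\ell''$ for minus the Hessian, viewed as an endomorphism. We use three standard facts.
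\begin{itemize}
\item[(G1)] We have $\ell'(Y)=-\EE[Z|Y]$, $\ 1-\Pi(Y)=\operatorname{Cov}(Z|Y)$, and $\EE\|\ell'(Y)\|^2=\EE\tr\Pi(Y)$. Every derivative of $\ell$ at $Y$ is a polynomial in conditional moments of $Z$, so its moments are bounded independently of $\mu$ and of the norm.
\item[(G2)] If $\mu$ is moved by Wasserstein distance $o(1)$ for this norm, then the density and its derivatives change by $o(1)$ in $L^1$. So the law of $\Pi(Y)$ and its moments change by $o(1)$.
\item[(G3)] If the covariance of $Z$ varies in a symmetric direction $R$, then $\dot\ell=\frac12\tr R(\ell''+\ell'\otimes\ell')$. The entropy $H$ of $Y$ has first derivative $\frac12\EE\tr(R\Pi)$ and second derivative $-\frac12\EE\tr(R\Pi R'\Pi)$.
\end{itemize}
For $b\in\tilde B$ and $t\in\Rc=(-\infty,\kappa/2)^q$, put $\|z\|_{b,t}^2=\sum D^{2t_i}\|p_iz\|_b^2$. We fix $o\in\tilde B$ and abbreviate $\|\cdot\|_t=\|\cdot\|_{o,t}$.

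\begin{lemma}\label{dich}
Let $t$ be uniform in a fixed compact cube in $\Rc$, and use the norm $\|\cdot\|_t$. There are subsets $I(x,t)\subseteq\{1,\dots,q\}$ such that, in probability, $\ell'(x)=o(1)$ and both $\Pi(x)$ and $\Pi(Y)$ equal $\sum_{i\in I(x,t)}p_i+o(1)$.
\end{lemma}

\begin{proof}
Let $b$ vary. By \eqref{hodge}, the covariance has derivatives $-2S_1,-2S_2$ and Laplacian $4(S_1^2+S_2^2)$. With $\partial_{\mathbf1}=\sum\partial_{t_i}$, (G3) gives
\begin{align*}
\textstyle\sum_j\EE\|[S_j,\Pi]\|^2&=\Delta H+L^{-1}\partial_{\mathbf1}\EE\tr\bigl((S_1^2+S_2^2)\Pi\bigr),\\
\EE\|[p_i,\Pi]\|^2&=L^{-2}\partial_{t_i}^2H+L^{-1}\partial_{\mathbf1}\EE\tr(p_i\Pi).
\end{align*}
By (G1), every term on the right except $\Delta H$ has average $O(1/L)$ over $t$. The form $d_bH$ is bounded, and by (G2) it is invariant under each deck transformation up to $o(1)$, as are the left sides. There are cutoff functions on $B^\circ$ that equal $1$ on any given compact set and whose gradient is arbitrarily small in $L^1$. Lift them with a partition of unity and integrate by parts. It follows that both left sides tend to $0$ in mean over $t$ and over compact subsets of $\tilde B$.

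Now consider the random functions $(b,y)\mapsto\ell_{b,t}(x+\sum D^{-t_i}p_iy)-\ell_{o,t}(x)$. By (G1), (G3) and Sobolev's inequality, their laws are tight in $C^\infty(\tilde B\times V)$, and their derivatives at any point have bounded moments. Let $\ell$ be a limit in law. Almost surely it satisfies the heat equation in (G3), and $\Pi(b,y)$ commutes with $S_1$, $S_2$ and the $p_i$ everywhere.

The third derivative $\ell'''$ is symmetric, and each $S_j$ may be moved from one of its arguments to another. Hence
\[
\ell'''(S_1S_2v,v',v'')=\ell'''(v,S_1v',S_2v'')=\ell'''(S_2S_1v,v',v'').
\]
Since $S_1$ and $S_2$ anticommute, $\ell'''$ vanishes when one argument lies in their common image. Differentiating the heat equation twice in $y$ now gives $\nabla_j\Pi=-2S_j\Pi(1-\Pi)$. Differentiating $[S_2,\Pi]=0$ then gives
\[
[\nabla_1S_2,\Pi]=2R,\qquad R=[S_2,S_1]\Pi(1-\Pi).
\]
As $R$ commutes with $\Pi$, we get $\tr R^2=0$. As $R$ is antisymmetric, $R=0$. Since $[S_2,S_1]=2iS_1^2$, we conclude that $S\Pi(1-\Pi)=0$ and that $\Pi$ is independent of $b$.

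Thus $\Pi$ is self-adjoint for every $\|\cdot\|_b$, so it commutes with $\gamma^*\gamma$ for all $\gamma\in\Gamma$. Taking $\gamma=u^j$, it commutes with $N+N^*$ and $N^*N$. It therefore commutes with $N$, which is $N+N^*$ composed with the projection onto $(\ker N)^\perp$. The same holds for the conjugates of $N$, so $\Pi$ commutes with $G$. The image of $\Pi(1-\Pi)$ is an invariant subspace on which the norm is flat, so it is zero by Lemma~\ref{mono}. Hence $\Pi$ is a sum of some of the $p_i$, and by continuity it is independent of $y$. Finally $\ell'(Z)=\ell'(0)-\Pi Z$, so the third identity in (G1) gives $\ell'(0)=0$.
\end{proof}

Call $\lambda\in\RR_{>0}^q$ a \emph{growth vector} if $\lambda=\mathbf1=(1,\dots,1)$, or if some $\gamma_0\in\Gamma$ satisfies $\|\gamma_0^j|_{V_i}\|\asymp\exp(j\lambda_i)$ for all $i$.

\begin{lemma}\label{noret}
Fix $i$ and a growth vector $\lambda$. Let $t,t'$ be independent and uniform in two cubes, both in a sufficiently small neighborhood of a given point of $\Rc$. Suppose that $v=t'-t$ always satisfies $v_i>0$ and $v_j/\lambda_j>v_i/\lambda_i$ for $j\ne i$. Then w.h.p.\ $i\in I(x,t)$ implies $i\in I(x,t')$.
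\end{lemma}

\begin{proof}
Choose a power $\gamma$ of $u$ or of $\gamma_0$ with $\|\gamma|_{V_j}\|\le D^{v_j/2}$ for all $j$ and $\|\gamma|_{V_i}\|\gg D^{v_i/2}$. Put $\|z\|_*=\|\gamma z\|_{(t+t')/2}$. As $\gamma$ is symplectic, $\|\cdot\|_t\le\|\cdot\|_*\le\|\cdot\|_{t'}$, and each inequality is sharp up to a constant somewhere on $V_i$. Since $W(\gamma\mu,\mu)\le D^{C|v|}\delta$, (G2) and Lemma~\ref{dich} show that $\Pi_*(Y_*)$ is also w.h.p.\ close to a sum of some of the $p_j$.

Couple the Gaussians so that $Z_t-Z_*$, $Z_*-Z_{t'}$ and $Z_{t'}$ are independent. Choose $\xi\in V_i^*$ with $\Var\xi(Z_t)=1$ and $\Var\xi(Z_*)\gg1$. Conditioning in addition on $Z_t-Z_*$ gives
\[
\Var(\xi(Z_t)\mid Y_t)\ge\EE\bigl[\Var(\xi(Z_*)\mid Y_*)\bigm|Y_t\bigr].
\]
So by (G1), w.h.p.\ $\Pi_*$ is close to $1$ on $V_i$ if $\Pi_t$ is. Repeat the argument with the pair $\|\cdot\|_*,\|\cdot\|_{t'}$.
\end{proof}

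\begin{proof}[Proof of Proposition~\ref{sep}]
Lift $\mu$ to a periodic measure on $V$ and put
\[
h_x(t)=-L^{-1}\log\int_V\exp\bigl(-\tfrac12\|x-x'\|_t^2\bigr)\,d\mu(x').
\]
Atoms have mass at least $1/D$, so $h_x\le1$. If $\sum t_i=0$ and $0\ne v\in\Lambda$, then the images of $v$ under a fixed basis of the ring spanned by $\Gamma$ generate a sublattice of full rank, so $\|v\|_t\gg1$. Hence $h_x\ge-O(1/L)$ on that hyperplane. By (G1) and Lemma~\ref{dich},
\[
\partial_{t_i}h_x=\tr p_i(1-\Pi(x))+\|p_i\ell'(x)\|^2=(2g/q)\mathbf1_{i\notin I(x,t)}+o(1),
\]
and these derivatives have bounded moments. So along a subsequence $h_x$ converges in law, locally uniformly on $\Rc$, to a Lipschitz function $h$ with $\partial_{t_i}h=(2g/q)\theta_i$ and $0\le\theta_i\le1$.

For two cubes $U,U'$ as in Lemma~\ref{noret} we have $\int_U(1-\theta_i)\int_{U'}\theta_i=0$ almost surely. By Lebesgue's density theorem $\theta_i\in\{0,1\}$ almost everywhere. Moreover, as distributions,
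\begin{equation}\label{monot}
\partial_{t_j}\theta_i\le0\quad(j\ne i),\qquad\partial_\lambda\theta_i\le0\quad\text{for every growth vector $\lambda$}.
\end{equation}

If $q=g$, we claim that also $\partial_{t_i}\theta_i\le0$. By Lemma~\ref{numer} and Zariski density, there is a $\gamma\in\Gamma$ such that the numbers $|\tr(N\gamma|_{V_i})|$ are non-zero and distinct. For large $j$, the element $u^j\gamma$ provides a growth vector $\lambda$ with distinct entries. By \eqref{monot}, the gradient of $h$ has locally bounded variation, and it takes finitely many values. So the Hessian of $h$ is carried by the jump set \cite{AFP}. Being symmetric of rank one, its density there is a positive multiple of $\pm\sigma\otimes\sigma$ with $0\ne\sigma\in\{0,\pm1\}^q$. If the sign were $+$, then \eqref{monot} for the coordinate directions and for $\mathbf1$ would force $\sigma$ to have exactly two non-zero entries, of opposite signs. Then \eqref{monot} for $\lambda$ would give $\sigma\cdot\lambda=0$, which is false. This proves the claim.

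In all cases, then, $\theta_i$ is non-increasing along a vector with entries in $\{0,1\}$, having $i$th entry $1$ and entry sum $e$. If $\theta_i(t)=1$ at a generic $t$, we move backwards along this vector to the hyperplane $\sum t_j=0$ and find that $1\ge h(t)\ge(2g/q)\sum t_j/e$. So $h$ is constant where $q^{-1}\sum t_j>e/2g$. In particular $h_x(a_1\mathbf1)-h_x(a_3\mathbf1)\to0$ in probability for $a_2<a_3<\kappa/2$. The integral defining $h_x(a_3\mathbf1)$ has a negligible contribution from outside $B(x,D^{-a_2})$, and the proposition follows.
\end{proof}

\section{A Bound for Approximate Three-Term Relations}

\begin{proposition}\label{three}
Fix $M\ge1$. There is a set $E\subset X$ with $\m(E)=1-o(1)$ and the following property. Let $|a_1|,|a_2|\le D^\e$ be integers, and put
\[
z=x(\om_0)+a_1x(\om_1)+a_2x(\om_2).
\]
Let $\nu$ be a measure on triples of sheets over a common point of $\U$, supported where $\om_0\in E$ and $D^{-M}\le\|z\|\le s$. Suppose that its three marginals are $\ll\m$, and that its $(\om_1,\om_2)$-marginal is $\ll R\,\m_2$ with $R\ge1$. Then its total mass satisfies
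\[
|\nu|\ll D^{C\e}\bigl((\delta/s)^2+R(s/\rho)^2\bigr).
\]
\end{proposition}

Here $\ll$ between measures means domination up to a constant factor.

\begin{proof}
We may assume that $\delta_1:=D^\e\delta\le s\le\rho/4$. Run hyperbolic Brownian motion on $B^\circ$ and lift it to the fiber powers of $X$. It avoids the branch points and is reversible for $\m_j$. We follow the shortest lift of $z$ continuously, and call a path \emph{quiet} on a time interval if $\int\|\nabla z\|^2dt\le s^2$ there. We record three consequences of It\^o's formula.
\begin{itemize}
\item[(B1)] By \eqref{hodge}, $\phi=\log(\|z\|^2+s^2)$ satisfies $|d\phi|^2+|\Delta\phi|\ll1+\|\nabla z\|^2/s^2$. So from any starting point, the probability that a path of duration $\e L$ is quiet and that $\phi$ varies by more than $C\e L$ on it is $o(1)$.
\item[(B2)] Until $\|z\|$ reaches $\rho$, the process $\log|z|-\frac12\int k_0\,dt$ is a submartingale, by Lemma~\ref{norm}.
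\item[(B3)] Take $\beta=2-\e$. By Lemma~\ref{norm}, $F=(|z|^2+s^2)^{-\beta/2}$ satisfies $\Delta F\le CF\|\nabla z\|^2/s^2$. So $F\exp(-Cs^{-2}\int\|\nabla z\|^2dt)$ is a supermartingale.
\end{itemize}

\emph{Step 1: Regular paths.}
Partition each $A_b$ measurably into cells of diameter at most $\delta_1$, so that each ball of radius $\delta_1$ meets $O(1)$ cells. Let $w_0(\om)$ be the $\mu_b$-mass of the cell of $x(\om)$, and let $w(\om)=\mu_b(B(x(\om),2\rho))$. The ratio $\mu_b(B(x,\delta_1))/w_0$ has bounded mean. So $w\le D^{o(1)}w_0$ w.h.p., by Proposition~\ref{sep}.

Put $t_j=j\e L$. Apply (B1), with $s=\delta_1$, to the difference of a random sheet and a random sheet in the same cell. By \eqref{betti} the path is quiet w.h.p., so w.h.p.\ the two are within $\rho$ at time $t_1$. Hence w.h.p.
\[
w(\om(t_1))\ge\tfrac12w_0(\om(0))\ge D^{-o(1)}w(\om(0)).
\]
By reversibility the opposite inequality holds too. Call the path of a sheet \emph{regular} if
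\[
w(\om(t_j))\le D^\e w_0(\om(0))\ \text{ and }\ T(t_j)\le L\quad(j\le j_0),\qquad\int_0^{t_{j_0}}k_0\,dt\ge20ML.
\]
For a large fixed $j_0$, the preceding remarks and the ergodic theorem show that a stationary path is regular w.h.p. Let $E_0$ be the set of sheets from which the path is regular with probability at least $9/10$. Its complement has measure at most $\eta^2$, for some $1/L\le\eta=o(1)$.

\emph{Step 2: The set $E$.}
Let $E$ consist of the $\om$ with the following property: for every ball of radius $D^{-M}/4$ whose center is at distance at least $D^{-M}$ from $x(\om)$, a proportion at least $\eta$ of the sheets in the cell of $\om$ lie in $E_0$ and outside the ball.

Discard the cells in which $E_0$ has proportion less than $1-\eta$; they have measure at most $\eta$. In any other cell, each $\om\notin E$ provides a ball containing a proportion $1-2\eta$ of the cell. Any two such balls meet, so all such $\om$ lie outside the first of them. Thus $\m(E)\ge1-3\eta$.

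Replace $\om_0$ by a random sheet of its cell, and keep only the triples with $\om_0\in E_0$ and $\|z\|\ge D^{-M}/4$. We obtain a measure $\nu'$ with marginals $\ll\m$, supported on $\|z\|\le2s$, such that
\[
|\nu'|\ge|\nu|/L\quad\text{and}\quad\nu'\ll R\,\m_3/w_0(\om_0).
\]

\emph{Step 3: Escape.}
Start the motion from $\nu'$. By (B2), the expectation of $\int k_0\,dt$ up to the time at which $\|z\|$ reaches $\rho$ is at most $2ML$. So from every starting triple, with probability at least $4/5$, the path of $\om_0$ is regular and $\|z\|$ reaches $\rho$ before time $t_{j_0}$. By \eqref{betti}, the paths that are not quiet on $[0,t_{j_0}]$ have mass $O(LD^{2\e}\delta^2/s^2)$.

Let $\mathcal A_j$ be the event that the path is regular and quiet, and that at time $t_j$ we have $\|z\|\le\rho$ and $\|z\|^2+s^2\ge D^{-C\e}\rho^2$. By (B1), there is a $j<j_0$ with
\begin{equation}\label{escape}
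|\nu'|\ll\nu'(\mathcal A_j)+LD^{2\e}(\delta/s)^2.
\end{equation}

\emph{Step 4: Time reversal.}
By regularity, $\nu'(\mathcal A_j)\ll RD^\e\,\EE_{\m_3}[\mathbf1_{\mathcal A_j}/w(\om_0(t_j))]$. On $\mathcal A_j$ the vector $z(t_j)$ is the shortest lift, because $T(t_j)\le L$. Condition on the triple at time $t_j$ and run the path backwards. By (B3), it is quiet and ends with $\|z\|\le2s$ with probability at most $D^{C\e}(s/\rho)^2$. Finally
\[
\int_{\|z\|\le\rho}\frac{d\m_3}{w(\om_0)}\le1,
\]
since for fixed $\om_1,\om_2$ the point $x(\om_0)$ lies in a ball of radius $\rho$, whose mass is at most $w(\om_0)$. So $\nu'(\mathcal A_j)\ll D^{C\e}R(s/\rho)^2$, and \eqref{escape} completes the proof.
\end{proof}

\section{Arithmetic Progressions at a Cusp}

Put $K_0=\lfloor D^\e\rfloor$. Let $J=2K_0$ in case (a), and $J=\lfloor(\rho/\delta)^{1/6}\rfloor$ in case (b). In this section $b$ is random in a subset of $\U$ of measure $\gg1$ that consists of uniformly good points, and $\om$ is uniform in $\Omega_b$.

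\begin{proposition}\label{prog}
There are permutations $\pi^{(0)}=1,\pi^{(1)},\dots,\pi^{(J)}$ of $\Omega_b$ and a function $\xi\colon\Omega_b\to\TT$, depending on $b$ and on auxiliary random choices, such that for each $j$, w.h.p.\ and uniformly in $j$,
\begin{equation}\label{ap}
x(\pi^{(j)}\om)=x(\om)+j\xi(\om)+O(D^{C\e}\delta),\qquad\xi(\om)=Nx(\om)+O(D^{C\e}\delta).
\end{equation}
In case \textup{(b)} we also have, w.h.p., $\|jNx(\om)\|>\delta^{2/3}$ for all $1\le j\le J$.
\end{proposition}

\begin{proof}
In case (a), take $\pi^{(j)}=\pi_u^j$ and $\xi=Nx$. So assume that we are in case (b), where $r=g$ and $Nx=Q_0y$.

Put $H=J^2$, and let $\zeta_0$ be the coordinate of $b$. Start a planar Brownian motion at $\zeta_*=\zeta_0+s_0+iH$, with $s_0$ uniform in $[-H,H]$, and stop it when it leaves the strip $0<\im(\zeta-\zeta_0)<2H$. Lift it to $X$ from a uniform sheet $\om_*$. Let $\varphi\in\CC^g$ be the difference between a continuous lift of $x$ and the flat section with the same initial value. It is holomorphic along $X$, and $\im\varphi=(\im\tau)(y-y_*)$.

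Let $p=2-\e$. We claim that
\begin{equation}\label{lp}
\bigl\|\sup|y-y_*|\bigr\|_p\ll L\delta,\qquad\bigl\|\sup|\varphi|\bigr\|_p\ll HL\delta.
\end{equation}
Use Euclidean derivatives in $\zeta$. The occupation density of the motion, modulo integer translations, is $O(T)$. So $\EE\int|dy|^2dt\ll\delta^2$ by \eqref{cusp} and \eqref{betti}. Since $\im\tau$ and $(\im\tau)y$ are harmonic, the drift of $y$ is $O(|dy|/T)$. The integral $\int T^{-2}dt$ has mean $O(L)$ from every starting point, so all its moment norms are $O(L)$. The first bound follows from the inequalities of Doob and H\"older. The real and imaginary parts of $\varphi$ have the same quadratic variation, so the second follows from the Burkholder--Davis--Gundy inequalities.

Given $\zeta_0,s_0,\om_*$, let $F(\zeta)$ be the conditional mean of the final value of $\varphi$, given that the exit point is $\zeta$. The product of $\varphi$ with a bounded holomorphic function of $\zeta$ is a martingale starting at $0$. Hence $F$ is the boundary value of a function in the Hardy space $H^p$ of the strip.

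Write $F=F_1+F_2$ in $H^p$, where $\im F_1$ equals $\im F$ on the lower edge and $0$ on the upper edge, and $\operatorname{Re}F_1(\zeta_*)=0$. By \eqref{lp} and M.~Riesz's theorem, the norms of $F_1$ and $F_2$ are $O(L\delta)$ and $O(HL\delta)$ in $p$th mean. The function $F_2$ is real on the lower edge. By reflection it extends to $|\zeta-\zeta_0|\le H$, where it is bounded by a constant times its norm.

For fixed $0\le j\le J$, the displacement from $\zeta_*$ to $\zeta_0+j$ has a law dominated by a constant times harmonic measure. So the bound for $F_1$ holds at $\zeta_0+j$, and \eqref{lp} holds for paths conditioned to exit there. Taylor's formula for $F_2$ gives, in $p$th mean,
\begin{equation}\label{taylor}
F(\zeta_0+j)=F(\zeta_0)+jF_2'(\zeta_0)+O(L\delta),\qquad F_2'(\zeta_0)=O(L\delta).
\end{equation}

For each $j$ choose a path conditioned to exit at $\zeta_0+j$. It gives a bijection $\sigma_j\colon\Omega_{\zeta_*}\to\Omega_b$ and a final value $\varphi_j$, and
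\[
x(\sigma_j\om_*)-x(\sigma_0\om_*)=jQ_0y_*+\varphi_j-\varphi_0.
\]
Let $\sigma_j',\varphi_j'$ come from an independent choice of the path. Then $\varphi_j-\varphi_j'$ is a lift of $x(\sigma_j\om_*)-x(\sigma_j'\om_*)$. Apply Proposition~\ref{three} with $(a_1,a_2)=(-1,0)$, an independent $\om_2$, and $R=1$, at the dyadic scales $s$ between $\delta$ and $H^2\delta$. Use \eqref{lp} for larger scales. Since $H^3\le\rho/\delta$, we get
\[
\EE\bigl[\mathbf1_{\sigma_j\om_*\in E}|\varphi_j-\varphi_j'|\bigr]\ll D^{C\e}\Bigl(\delta+\frac{(H^2\delta)^3}{\rho^2}\Bigr)+\frac{(HL\delta)^p}{(H^2\delta)^{p-1}}\ll D^{C\e}\delta.
\]
Averaging over the second path shows that $\varphi_j=F(\zeta_0+j)+O(D^{C\e}\delta)$ w.h.p. With \eqref{taylor}, this proves \eqref{ap} for $\pi^{(j)}=\sigma_j\sigma_0^{-1}$ and $\xi=Q_0y_*+F_2'(\zeta_0)$.

Suppose that the last assertion fails for a proportion $\gg1$ of the sheets. By almost invariance it fails, up to a constant factor in $\delta^{2/3}$, for the same proportion and for each conjugate of $N$. By Lemma~\ref{mono}(b) there are arbitrarily many conjugates with pairwise transverse kernels, and two of the corresponding events overlap in measure $\gg1$. Hence some integer $1\le n\ll J^2$ satisfies $\|nx\|\ll J\delta^{2/3}$ on a set of measure $\gg J^{-2}$. As $J\le\delta^{-1/6}$, Corollary~\ref{repcor} with $\eta=C\delta^{2/3}$ gives $\delta^{1/3}\ll\delta^{2(1-\e)/3}$, which is absurd.
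\end{proof}

\section{Spreading Out Torsion Points}\label{sec:orb}

Let $d=\dim G$, and choose conjugates $u_i=1+N_i$ of $u$ such that $N_1,\dots,N_d$ is a basis of $\g$. The free group $\mathcal F$ on $d$ letters acts on $\TT$ through the $u_i$, and its image is Zariski dense in $G$. Fix $\e'>0$, small in terms of $\e$. We call a word \emph{short} if it has length at most $\e'L$, or is a power of one letter with exponent at most $D^{\e'}$ in absolute value. We call it \emph{admissible} if it is a product of $O(1)$ short words. For a torsion point $\tau\in\TT$, let $\ga(\tau)\subseteq\Oc$ be the annihilator of its image in $V/\Oc\Lambda$.

\begin{proposition}\label{spread}
For each $C_0$ there is a random admissible word $v$ such that
\[
\Pr(v\tau=\tau')\le D^{\e}\,\Nm\ga(\tau)^{-c}
\]
for all torsion points $\tau,\tau'$ of order at most $D^{C_0}$.
\end{proposition}

In this section all moduli are $D^{O(1)}$. So the number of divisors is $D^{o(1)}$, and the same is true of a constant raised to the number of prime factors. Let $\Gamma_n$ be the image of $\mathcal F$ modulo $n$, and put $U(j)=u_1^{j_1}\cdots u_d^{j_d}$.

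\begin{lemma}\label{dom}
\textup{(a)} A fixed integer polynomial map of generic rank $r$ sends a subset of $(\ZZ/n)^m$ of density $D^{-o(1)}$ to a set of size at least $n^rD^{-o(1)}$. In particular $|\Gamma_n|=n^dD^{o(1)}$.

\textup{(b)} Let $w$ be a fixed non-trivial word in two letters, and suppose that all prime exponents of $n$ are at most $m$. If $\mathcal Y\subseteq\Gamma_n$ has at least $\theta n^d$ elements, with $\theta\le1$, then $|w(\mathcal Y,\mathcal Y)|\ge\theta^{2+2md}n^dD^{-o(1)}$.
\end{lemma}

\begin{proof}
(a) Keeping $r$ components and adjoining $m-r$ coordinates, we reduce to a map from $\mathbb A^m$ to itself with Jacobian $h\ne0$. The set where $p^j\mid h$ has measure $O(p^{-c_1j})$, uniformly in $p$. So we may discard the points at which $t=\gcd(h,n)$ exceeds a suitable $D^{o(1)}$. By B\'ezout's theorem and $p$-adic change of variables, a fiber contains at most $t^mD^{o(1)}$ points with a given $t$. This proves the first claim. Applied to $U$, it gives the lower bound for $|\Gamma_n|$. The upper bound holds because $G(\ZZ_p)$ has $O(p^{jd})$ classes modulo $p^j$.

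(b) The map $w\colon G^2\to G$ is dominant \cite{Bo}. So for large $p$ it is smooth outside $O(p^{2d-1})$ points modulo $p$, and its fibers in the smooth locus have $O(p^{jd})$ points modulo $p^j$. Given a pair, let $t$ be the product of the primes $p\mid n$ that are small or at which the pair is not in the smooth locus. At most $n^{2d}D^{o(1)}/t$ pairs have a given $t$. So the most frequent $t$ in $\mathcal Y^2$ is at most $\theta^{-2}D^{o(1)}$. Each fiber contains at most $n^dt^{md}D^{o(1)}$ pairs with this $t$.
\end{proof}

\begin{lemma}\label{flat}
Given $C_0$ and $\eta>0$, there is a random admissible word whose law modulo any $n\le D^{C_0}$ is bounded by $D^{(d+3)\eta}n^{-d}$.
\end{lemma}

\begin{proof}
We use two known results.
\begin{itemize}
\item Since $G$ is perfect, the Cayley graphs of $\Gamma_n$ are expanders as $n$ ranges over the integers with bounded prime exponents \cite[Theorem~1]{SG}.
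\item If a symmetric probability $\nu$ on a finite group has $\|\nu*\nu\|_2\ge\|\nu\|_2/R$ with $R\ge2$, then there is an $R^{O(1)}$-approximate subgroup $\Hc$ with $|\Hc|\le R^{O(1)}\|\nu\|_2^{-2}$, some translate of which has $\nu$-mass at least $R^{-O(1)}$ \cite[Lemma~1.4.1]{Ta}.
\end{itemize}
Fix a rapidly increasing sequence of integers. Among its first $O(C_0/\eta)$ terms there are consecutive ones $m<m'$ such that the primes with exponent in $(m,m']$ contribute at most $D^\eta$ to $n$. Let $n_1$ be the part of $n$ with exponents at most $m$, and put $n_0=\prod p^{\lfloor\operatorname{ord}_p(n)/m'\rfloor}$ over the primes with exponent above $m'$. Since $n_0\le D^{C_0/m'}$, we may assume that $n_0^2\le D^{\e'}$ and $n_0^{d(2+2md)}\le D^\eta$. Put $l=2m'$ and $\bar n=n_1n_0^l\le D^{2C_0}$. Then $\gcd(n,\bar n)\ge nD^{-\eta}$, so it suffices to bound the law modulo $\bar n$ by $D^{2\eta}\bar n^{-d}$.

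Let $\nu_0$ be the law of a lazy random walk of length $O(L)$, long enough to be bounded by $2/|\Gamma_{n_1}|$ modulo every possible $n_1$. Let $\nu_1$ be the law of $U(j)$ with the $j_i$ uniform in $[1,D^{\e'}]$. Put $\nu=\nu_0*\nu_1*\check\nu_1*\nu_0$. It is enough to show that $\|\nu^{*j}\|_2^2\le D^{2\eta}\bar n^{-d}$ on $\Gamma_{\bar n}$ for some bounded $j$, since $\|\nu^{*2j}\|_\infty\le\|\nu^{*j}\|_2^2$.

If not, then repeated doubling gives a convolution power that violates this bound and to which the second result applies with $R=D^{o(1)}$. All bounded powers of the resulting $\Hc$ have size at most $\bar n^dD^{-2\eta+o(1)}$. Each of $\nu_0,\nu_1$ gives mass $D^{-o(1)}$ to a two-sided translate of $\Hc$. So $\Hc$ has density $D^{-o(1)}$ in $\Gamma_{n_1}$ and, by Lemma~\ref{dom}(a), in $\Gamma_{n_0^2}$. Let $\mathcal Y$ be the set of elements of $\Hc^2$ that are trivial modulo $n_0$.

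Write these elements as $1+n_0Y$. The $Y$ occupy $n_0^dD^{-o(1)}$ classes modulo $n_0$, and the logarithm shows that $2Y$ lies in $\g\cap\End\Lambda$ modulo $n_0$. An iterated commutator of $j$ of them is $1+n_0^j[Y_1,[\dots,Y_j]]$ modulo $n_0^{j+1}$. The iterated bracket $\g^j\to\g$ is dominant, so by Lemma~\ref{dom}(a) it takes $n_0^dD^{-o(1)}$ values. Multiplying over $j<l$, and by $\Hc$, we see that a bounded power of $\Hc$ has $n_0^{ld}D^{-o(1)}$ classes modulo $n_0^l$.

Modulo $n_1$, the set $\mathcal Y$ has at least $n_0^{-d}n_1^dD^{-o(1)}$ classes. Take a non-trivial word $w$ in the $l$th term of the lower central series of the free group on two letters. Then $w(\mathcal Y,\mathcal Y)$ is trivial modulo $n_0^l$, and by Lemma~\ref{dom}(b) it has at least $n_1^dD^{-\eta-o(1)}$ elements. So a bounded power of $\Hc$ has at least $\bar n^dD^{-\eta-o(1)}$ elements, a contradiction.
\end{proof}

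\begin{proof}[Proof of Proposition~\ref{spread}]
By Lemma~\ref{flat}, it suffices to show that the orbit of $\tau$ has at least $\Nm\ga(\tau)^cD^{-o(1)}$ elements. If $c=2$, this follows from strong approximation \cite{We}, by which the closure of the image of $\mathcal F$ is open in $\mathrm{SL}_2$ of the finite adeles of $F$.

Otherwise write $\tau=v/n$, where $n$ is the order. The $c\times c$ minors of $(N_1v,\dots,N_dv)$ are forms in $v$ with no common non-trivial zero. So for each $p\mid n$ one of them has $p$-adic absolute value $\gg1$, uniformly in $p$ and $v$. Restrict $j\mapsto U(j)v$ to the corresponding $c$ variables and $c$ coordinates. Its Jacobian has bounded degree and constant term $\gg1$, so the integral of its absolute value is $\gg1$. By change of variables, the image in $\ZZ_p^c$ has measure $\gg1$. The Chinese remainder theorem completes the proof.
\end{proof}

\section{Proof of the Lehmer-Type Height Bounds}

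Let $\mathcal F$ act on $\Omega_b$ through the permutations $\pi_i=\pi_{u_i}$, and write $x_v(\om)=x(v\om)$. For small $\e'$, every short word $v$ has matrix norm at most $D^\e$, and $\|x_v-vx\|\le D^\e\delta$ w.h.p. Conjugating by suitable $\pi_\gamma$, Proposition~\ref{prog} provides permutations $\pi_i^{(j)}$ for each $u_i$. We may take $\pi_i^{(1)}=\pi_i$, since $\pi_i$ also satisfies \eqref{ap}.

\begin{lemma}\label{exact}
We can choose a good $b$ and the $\pi_i^{(j)}$ so that, for every fixed $M$ and every admissible $v$, w.h.p.\ on $\Omega_b$,
\begin{equation}\label{lin}
x_v\circ\pi_i^{(K_0)}-x_v=K_0(x_v\circ\pi_i-x_v)+O(D^{-M}).
\end{equation}
\end{lemma}

\begin{proof}
Keep $b$ and the permutations random for now, and allow $v$ to depend on them. Put $\phi_v(j)=x_v(\pi_i^{(j)}\om)$, and let $j$ be uniform in $[1,J_0]$, where $J_0=\lfloor J/2K_0\rfloor$. Consider the six expressions
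\begin{gather*}
\phi_v(2j'-n)-2\phi_v(j')+\phi_v(n),\quad(n,j')=(0,j),\,(1,j),\,(0,K_0j),\,(K_0,K_0j),\\
\phi_v(K_0j')-K_0\phi_v(j')+(K_0-1)\phi_v(0),\quad j'=2j,\ 2j-1.
\end{gather*}
Each is a three-term expression $z_v$ as in Proposition~\ref{three}, and each of its three sheets is uniform. Outside an event of probability $o(1)$, the last two sheets determine $(\om,j)$. This is trivial in case (a), where $J_0=1$, and it follows from Proposition~\ref{prog} in case (b). So we may take $R=D/J_0$, or $R=1$ if that is larger. By \eqref{choice}, $R(\delta/\rho)^2$ is at most a fixed negative power of $D$, times $D^{C\e}$. Hence for any fixed $C'$, if $\e$ is small,
\[
\Pr\bigl(D^{-M}\le\|z_v\|\le D^{C'\e}\delta\bigr)=o(1).
\]
By \eqref{ap} we have $\|z_1\|\le D^{C\e}\delta$ w.h.p., and therefore $\|z_1\|\le D^{-M}$ w.h.p. If $v'$ is short, then $z_{v'v}=v'z_v+O(D^{2\e}\delta)$ w.h.p. So by induction $\|z_v\|\le D^{-M}$ w.h.p., for every admissible $v$ and every $M$. Up to such errors, the six relations give
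\begin{align*}
\phi_v(K_0)-\phi_v(0)&=\phi_v(2K_0j)-\phi_v(2K_0j-K_0)\\
&=K_0\bigl(\phi_v(2j)-\phi_v(2j-1)\bigr)=K_0\bigl(\phi_v(1)-\phi_v(0)\bigr).
\end{align*}
This is \eqref{lin}. As $v$ could be chosen to be the worst word with a given number of short factors, a diagonal argument lets us fix $b$ and the permutations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
All assertions about functions on $\Omega_b$ are meant w.h.p.

\emph{Step 1: Some differences are almost exactly equivariant.}
Let $\phi$ be a sum of $O(1)$ functions $x_v$, with $v$ admissible and with integer matrix coefficients of size $D^{O(1)}$. Suppose that $\|\phi\|\le\eta$, where $D^{-O(1)}\le\eta=o(1/K_0)$. By \eqref{lin}, the small vector $K_0(\phi\circ\pi_i-\phi)$ is congruent modulo $\Lambda$ to a vector of norm at most $3\eta$. The two are therefore equal, and
\[
\|\phi\circ\pi_i-\phi\|\le3\eta/K_0.
\]
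This can be iterated. Fix a word $w$ in the $l$th term of the lower central series of $\mathcal F$, with $l$ to be chosen. Then $w-1$ lies in the $l$th power of the augmentation ideal, so $\phi\circ w-\phi=O(K_0^{-l})$. The same holds for every \emph{deep} word, by which we mean a product of $O(1)$ conjugates of $w$ by admissible words.

Apply this to $\phi=x_{v'v}-v'x_v$ with $v'$ short, and use induction. If $w'$ is deep and $v$ is a product of $m$ short words, we get
\begin{equation}\label{equi}
x(vw'\om)-x(v\om)=v\bigl(x(w'\om)-x(\om)\bigr)+O(D^{(m-l)\e}).
\end{equation}

\emph{Step 2: These differences are almost torsion points.}
Put $y=x(w'\om)-x(\om)$. Proposition~\ref{spread}, for points of a prime order near $D^2$, gives a random admissible $v$ with $\Pr(v\lambda=\lambda')\le D^{-3}$ for all non-zero $\lambda,\lambda'\in\Lambda$. The left side of \eqref{equi} takes at most $D^2$ values. So for most $\om$ there is a set of words $v$, of probability at least $1/(2D^2)$, on which $vy$ is constant up to $O(D^{(m-l)\e})$. The differences of these matrices have no common kernel. Selecting $2g$ independent rows, we find that $y$ is within $D^{C_0-l\e}$ of a torsion point $\tau_{w'}(\om)$ of order at most $D^{C_0}$, where $C_0$ does not depend on $l$.

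Let $v_1$ be the random word given by Proposition~\ref{spread} for this $C_0$. Choose $l$ so large that the approximate identities between torsion points obtained from \eqref{equi}, for $v_1$ and for short words, are exact. The same count then gives $\Pr(v_1\tau_{w'}=\tau')\ge1/(2D^2)$ for some $\tau'$. Hence
\begin{equation}\label{order}
\Nm\ga(\tau_{w'})\le D^{2/c+\e}.
\end{equation}
From \eqref{equi} we also get, for fixed $j\ge0$ and short $v$,
\begin{equation}\label{cocycle}
\tau_{w^jw'}=(1+w+\dots+w^{j-1})\tau_w+w^j\tau_{w'},\qquad\tau_w(v\om)=v\,\tau_{v^{-1}wv}(\om).
\end{equation}
Every term of the lower central series is Zariski dense in $G$. So by Lemma~\ref{mono}(b) we may choose $w$ with $\det(w^j-1)\ne0$ for $1\le j\le j_1=\lceil1/\e\rceil$.

\emph{Step 3: An equivariant torsion approximation.}
Let $\gb=\ga(\tau_w)\cap\ga(\tau_{w'})$ and $\ga_j=\ga(\tau_{w^jw'})$ for $0\le j\le j_1$. By \eqref{cocycle} and the choice of $w$, there is a fixed integer $n_0\ne0$ with $n_0(\ga_j\cap\ga_{j'})\subseteq\gb$ whenever $j\ne j'$. So at each prime, all but at most one of the ideals $n_0\ga_j$ have valuation at least that of $\gb$. Thus $(\Nm\gb)^{j_1}\ll\prod_j\Nm\ga_j$, and \eqref{order} gives $\Nm\gb\le D^{2/c+C\e}$. By Minkowski's theorem, a non-zero endomorphism $\alpha\in\Oc$ with $\|\alpha\|\le D^{2/cf+C\e}$ kills both $\tau_w$ and $\tau_{w'}$. By the first inequality in \eqref{num}, $D^{C\e}\|\alpha\|\delta=o(1)$.

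Let $n_1=\det(w-1)$ and $\tilde x=\operatorname{adj}(w-1)\tau_w$, so that $\tilde x=n_1x+O(D^\e\delta)$. If $v$ is short, then $\tilde x(v\om)-v\tilde x(\om)$ is $O(D^{2\e}\delta)$. By \eqref{cocycle}, it is killed by the $\alpha$ attached to $w'=v^{-1}wv$. Hence it is zero. By composition, $\tilde x(v\om)=v\tilde x(\om)$ for every admissible $v$.

Taking $v=v_1$, Proposition~\ref{spread} shows that, for most $\om$, the ideal $\ga(\tilde x(\om))$ is shared by at least $\frac12D^{-\e}\Nm\ga(\tilde x(\om))^c$ sheets.

\emph{Step 4: Conclusion.}
There is an $R\le D^{2/c+\e}$ such that $\Nm\ga(\tilde x)\asymp R$ for a proportion $\gg1/L$ of these $\om$. There are $O(R)$ ideals of such a norm. So one of them occurs on a set of measure
\[
\theta\ge D^{-C\e}\max\{1/R,\ R^c/D\}.
\]
On this set $\tilde x$ is killed by a single non-zero endomorphism $\alpha$ with $\|\alpha\|\ll R^{1/f}$, and so $\|n_1\alpha x\|\ll D^\e R^{1/f}\delta$. Corollary~\ref{repcor} with $\eta\asymp R^{1/f}\delta$ gives $\theta\le D^{C\e}R^{1/f}\delta$. Therefore
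\[
D^{\kappa/2}=\delta^{-1}\le D^{C\e}\min\{R^{1+1/f},\,DR^{1/f-c}\}\le D^{(1+1/f)/(c+1)+C\e}.
\]
By the second inequality in \eqref{num}, $\kappa\le\kappa_0+C\e$. This is false for small $\e$, and Theorem~\ref{main} is proven.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Over a finite extension of $K$, the variety $A$ is isogenous to a product of geometrically simple varieties. The height of $P$ is comparable to the sum of the heights of its components, one of which is positive. For a factor of dimension at least $2$, Theorem~\ref{main}(a) applies with $\kappa_0\le3/2$. For a non-isotrivial elliptic factor we use the exponent $2$ of \cite{Si}. An isotrivial factor has potentially good reduction everywhere, so it satisfies \eqref{lehmer}, as noted in Section~\ref{sec:over}. This proves (a). Parts (b) and (c) are instances of Theorem~\ref{main}(b).
\end{proof}

\end{document}
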